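\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\oo}{{\omega_1}}
\newcommand{\oot}{{\omega_2}}
\newcommand{\ooh}{{\omega_3}}
\newcommand{\acal}{{\mathcal A}}
\newcommand{\bcal}{{\mathcal B}}
\newcommand{\gcal}{{\mathcal G}}
\newcommand{\ncal}{{\mathcal N}}
\newcommand{\scal}{{\mathcal S}}
\newcommand{\str}{{\mathfrak A}}
\newcommand{\setm}{\setminus}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\case}[1]{\medskip\noindent{\bf #1}}

\title[An initially $\omega_2$-compact and non-compact space]
{Forcing a countably tight, initially $\omega_2$-compact and
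non-compact space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Answering a question of Juh\'asz and Soukup, we force a normal,
locally compact, countably tight space $X$ which is initially
$\oot$-compact without being compact. Each closed subset of $X$ is
compact or omits at most $\oot$ of the $\ooh$ points of $X$. The space
is scattered, of width $\omega$ and height $\ooh$, so the theorem of
Baumgartner and Shelah on thin very tall spaces is also lifted from
$\oot$ to $\ooh$.
\end{abstract}

\maketitle

\section{Introduction}\label{sc:int}

A space is {\em initially $\kappa$-compact} if its open covers of size
at most $\kappa$ have finite subcovers. Van Douwen and Dow asked
whether a countably tight, initially $\oo$-compact $T_3$ space has to
be compact. This is so under CH and under PFA (see \cite{JS} for the
history), but M.~Rabus \cite{Ra} forced a counterexample.
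I.~Juh\'asz and L.~Soukup \cite{JS} then forced a normal, locally
compact, scattered counterexample of size $\oot$ in which every closed
set, or else its complement, has size at most $\oo$. Later Juh\'asz,
Koszmider and Soukup \cite{JKS} obtained a first countable example,
Brech and Koszmider \cite{BK} adapted the forcing so as to get
hereditarily separable spaces, and Dow \cite{Dow} showed that first
countable examples can coexist with Martin's Axiom.

These results do not go beyond initial $\oo$-compactness. Problem~2 of
\cite{JS} asks whether ZFC proves that countably tight, initially
$\oot$-compact $T_3$ spaces are compact. As is pointed out there, the
difficulty is shared by an older problem. Baumgartner and Shelah
\cite{BS} forced a locally compact scattered space of width $\omega$
and height $\oot$, that is, with $\oot$ Cantor--Bendixson levels, all of
them countable. Mart\'{\i}nez \cite{Ma} reached every height below
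$\ooh$, but the $\Delta$-functions on which these constructions rest
are not available on $\ooh$; see \cite{Ba} for a survey. As far as we
know, both problems have remained open. We solve them with one space.

\begin{theorem}\label{tm:intro}
Assume CH and $\square_{\oot}$. In some cardinal preserving generic
extension there is a locally compact scattered Hausdorff space $X$ of
width $\omega$ and height $\ooh$ which is normal, countably tight,
initially $\oot$-compact and non-compact. Moreover, if $F\subset X$ is
closed, then $F$ is compact or $|X\setm F|\le\oot$.
\end{theorem}

The hypotheses hold in the constructible universe, so no large
cardinals are involved. We do not know how to replace $\oot$ by an
arbitrary cardinal, and our space is not first countable; these
questions are stated at the end of the paper.

The outline of the proof is that of \cite{BS} and \cite{JS}: a
$\sigma$-closed forcing adds an auxiliary object, the space is added by
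finite conditions, and the main work is the amalgamation of twins. The
arguments for lemmas \ref{lm:tight} and \ref{lm:tail} are also modelled
on \cite{JS}. We use two tools of Todor\v cevi\'c, walks along a square
sequence \cite{To2} and models as side conditions \cite{To1}. Side
conditions were applied to thin very tall spaces in \cite{VV} and
\cite{MW}. Ours are arbitrary finite subsets of a fixed stationary
family, as in the framework of Jakob and Krueger \cite{JK}.

What is different here is the kind of information that a condition
carries. It assigns to a point $y$ an image $y\cdot t$ on each higher
level $t$, and these maps must commute along the steps of walks and
along certain longer steps determined by the side conditions. The first
requirement takes care of $\oot$ and the second of $\oo$. (Requiring
intermediate points on prescribed levels is an idea that also occurs in
\cite{Ma}.) In the rest of this section we describe these steps.

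Fix a $\square_{\oot}$-sequence $\langle C_t:t<\ooh\rangle$. Thus
$C_0=\emptyset$, $C_{t+1}=\{t\}$, for limit $t$ the set $C_t$ is club in
$t$, the order type $o(t)$ of $C_t$ is at most $\oot$, and
$C_s=C_t\cap s$ whenever $s$ is a limit point of $C_t$. We write
$s\sqsubseteq t$ if $s=t$ or $s$ is a limit point of $C_t$, and we call
$t$ {\em long} if $o(t)=\oot$. Let $\langle c_t(i):i\le o(t)\rangle$ be
the increasing enumeration of $C_t\cup\{t\}$, and for $\sigma\le t$ put
$$
\pos_t(\sigma)=\otp(C_t\cap\sigma).
$$
Let $\str$ be the structure on $\ooh$ with the ordering, the constants
$\oo$ and $\oot$, the functions $o$, $c$, $\pos$, and a function $g$
such that $g(\nu,\cdot)$ maps $|\nu|$ onto $\nu$ for each $\nu<\oot$. A
{\em model} will mean a countable elementary substructure $K$ of $\str$.
Its {\em height} is the ordinal $\hgt K=K\cap\oo$.

\begin{lemma}\label{lm:basic}
Let $K,N\prec\str$.
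\begin{enumerate}
\item[(a)] If $\sigma<t\in K$ and $i=\pos_t(\sigma)\notin K$, then
$j=\min(K\setm i)$ is a limit ordinal and $c_t(j)=\min(K\setm\sigma)$.
\item[(b)] If $N\cap\oo\subset K$, then $K\cap N\cap\oot$ is an initial
segment of $N\cap\oot$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $i<j\le o(t)$, and $K$ is closed under predecessors, so $j$
is a limit. Clearly $c_t(j)\in K\setm\sigma$. If
$\xi\in K\cap[\sigma,t)$, then $i\le\pos_t(\xi)\in K$, hence
$\pos_t(\xi)\ge j$ and $\xi\ge c_t(j)$.

(b) If $j\in K\cap N\cap\oot$ and $i\in N\cap j$, then $i=g(j,\xi)$ for
some $\xi\in N\cap\oo$.
\end{proof}

The next notion will take the place of a $\Delta$-function.

\begin{definition}\label{df:tame}
(1) Let $i<\oot$. A sequence $K_0,\dots,K_k$ of models is an
{\em $i$-chain} if no $K_l$ contains $i$, and $K_l\cap K_{l+1}$ meets
the interval $(i,\oot)$ for each $l<k$.

(2) A family $\scal$ of models is {\em tame} if the following hold for
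all $K,N\in\scal$.
\begin{enumerate}
\item[(T1)] If $\hgt K<\hgt N$, then every common limit point of $K$ and
$N$ belongs to $N$.
\item[(T2)] If $\nu<\oot$ is a common limit point of $K$ and $N$, then
it is a limit point of $K\cap N$.
\item[(T3)] Let $i\in N\cap\oot$ and let $K_0,\dots,K_k\in\scal$ be an
$i$-chain of models of height at least $\hgt N$. If $s\in K_0\cap N$ and
$s'\in K_k\cap N$ are long and $c_s(i+\omega)=c_{s'}(i+\omega)$, then
$s=s'$.
\end{enumerate}
\end{definition}

In section \ref{sc:tame} we force a tame family which is stationary in
$[\ooh]^\omega$.

\begin{definition}\label{df:step}
Let $\sigma\le t<\ooh$ and $i=\pos_t(\sigma)$. The {\em plain step} from
$t$ toward $\sigma$ is the ordinal $c_t(i)$. If $K$ is a model and
$t\in K$, then the {\em $K$-step} from $t$ toward $\sigma$ is
$c_t(\min(K\setm i))$. If $\ncal$ is a set of models, then an
{\em $\ncal$-step} is a plain step or a $K$-step with $K\in\ncal$.

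A finite set $L\subset\ooh$ is {\em $\ncal$-closed} if $0\in L$ and,
whenever $\sigma<t$ are in $L$, the ordinal $\sup(C_t\cap\sigma)$ and
all $\ncal$-steps from $t$ toward $\sigma$ belong to $L$.
\end{definition}

Every $K$-step lies in $K$, and it is plain if $i\in K$. We shall often
use the following immediate consequence of the definition.
\begin{equation}\label{eq:step}
\parbox{0.82\textwidth}{If $e$ is a step from $t$ toward $\sigma$ and
$\sigma\le\tau\le e$, then $e$ is a step of the same kind from $t$
toward $\tau$.}
\end{equation}

\begin{lemma}\label{lm:closure}
Let $\ncal$ be a finite tame family.
\begin{enumerate}
\item[(a)] Every finite subset of $\oot+1$ has a finite closure under
the maps $i\mapsto\min(K\setm i)$, $K\in\ncal$.
\item[(b)] For any $N\subset\ooh$, every finite $L_0\subset\ooh$ is
contained in an $\ncal$-closed set $L$ such that $\sup(N\cap b)\in L$
for all $b\in L$.
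\end{enumerate}
\end{lemma}

\begin{proof}
(a) Otherwise K\"onig's lemma gives $j_0<j_1<\cdots$ and $K_n\in\ncal$
with $j_{n+1}=\min(K_n\setm j_n)$. Let $\nu=\sup_n j_n<\oot$. We may
assume that every $K_n$ occurs infinitely often, and so has $\nu$ as a
limit point. Take $n$ with $\hgt K_n$ minimal. By (T2) and lemma
\ref{lm:basic}(b) we have $K_n\cap\nu\subset K_{n+1}$. So
$j_{n+2}=j_{n+1}$, a contradiction.

(b) We list $L$ in decreasing order, starting from
$b_0=\max(L_0\cup\{0\})$. Suppose that $b_0>\dots>b_k=b>0$ are given.
Let $a$ be the largest ordinal below $b$ in the set
$$
\{0\}\cup L_0\cup\{\sup(N\cap b_l):l\le k\}\cup
\{\sup(C_{b_l}\cap b_m):l\le m\le k\}.
$$
Let $j$ be the largest ordinal below $o(b)$ in the closure of
$\{\pos_b(a)\}$ given by (a), and put $b_{k+1}=c_b(j)$. Then
$a\le b_{k+1}<b$. So the process reaches $0$, and it skips no element of
the displayed sets.

We check by induction on $k$ that each $\ncal$-step $e$ from $t=b_l$,
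$l\le k$, toward $b_{k+1}$ is in $L$. If $e\ge b$, then use
\eqref{eq:step} and the induction hypothesis. If $b_{k+1}<e<b$, then
$\sup(C_t\cap b)>a$, so $b\sqsubseteq t$. Hence $e=c_b(j')$ with
$j<j'=\min(K\setm j)<o(b)$ for some $K\in\ncal$, contrary to the choice
of $j$.
\end{proof}

\section{The forcing construction}\label{sc:forcing}

Throughout this section $\scal$ is a tame family. The points of our
space will come from $\ooh\times\omega$. The {\em level} of
$y=\langle\sigma,n\rangle$ is $\ell(y)=\sigma$. We use one more point
$\infty$, with $\ell(\infty)=\ooh$, and write $Y_+=Y\cup\{\infty\}$.

\begin{definition}\label{df:poset}
A {\em precondition} is a quadruple $p=\langle L,Y,\cdot,\ncal\rangle$
such that
\begin{enumerate}
\item[(i)] $L\subset\ooh$, $Y\subset L\times\omega$ and
$\ncal\subset\scal$ are finite;
\item[(ii)] for $y\in Y_+$ and $t<\ooh$, $y\cdot t$ is an element of
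$Y_+$ of level at least $t$; if $t\le\ell(y)$ then $y\cdot t=y$, and if
$\ell(y)<t\notin L$ then $y\cdot t=\infty$;
\item[(iii)] if $y\in Y$, $\ell(y)<t\in L$ and $e$ is an $\ncal$-step
from $t$ toward $\ell(y)$, then $(y\cdot e)\cdot t=y\cdot t$.
\end{enumerate}
The poset $P_\scal$ consists of the {\em conditions}, that is, the
preconditions for which also
\begin{enumerate}
\item[(iv)] if $\ell(y)<t$, then $y\cdot t=\infty$ or
$\ell(y\cdot t)=t$.
\end{enumerate}
We write $p=\langle L^p,Y^p,\cdot_p,\ncal^p\rangle$. For a condition $p$
and a precondition $q$ we put $q\le p$ if $L^q\supset L^p$,
$Y^q\supset Y^p$, $\ncal^q\supset\ncal^p$, and there is a map
$\pi:Y^q_+\to Y^p_+$ which fixes the points of $Y^p_+$, raises the level
of every other point, and satisfies
\begin{equation}\label{eq:ext}
\pi(y\cdot_q e)=\pi(y)\cdot_p e
\end{equation}
whenever $y\in Y^q$, $\ell(y)<t\in L^p$, and $e$ is either $t$ or an
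$\ncal^p$-step from $t$ toward $\ell(y)$.
\end{definition}

By \eqref{eq:step}, the equations in (iii) and \eqref{eq:ext} remain
true for steps toward any $\sigma\le\ell(y)$, since they are trivial
when $e\le\ell(y)$. We use this without further mention. In particular
the maps $\pi$ can be composed, so $\le$ is transitive. If $q\le p$,
$y\in Y^q_+$ and $x\in Y^p$, then
\begin{equation}\label{eq:pattern}
y\cdot_q\ell(x)=x\iff\pi(y)\cdot_p\ell(x)=x,
\end{equation}
because $x$ is the only point of level at least $\ell(x)$ that $\pi$
sends to $x$. So $\pi(y)$ is the lowest $x\in Y^p$ with
$y\cdot_q\ell(x)=x$, or $\infty$ if there is none. Thus $\pi$ is unique,
and we write $y^p$ for $\pi(y)$.

Extensions will be built as preconditions and then turned into
conditions by the next lemma.

\begin{lemma}\label{lm:lower}
Let $w=\langle L,Y,*,\ncal\rangle$ be a precondition and let $\Lambda$
be a set of pairs $\langle z,e\rangle\in Y\times L$ with $e<\ell(z)$.
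Assume that
\begin{enumerate}
\item[(a)] if $\ell(y)<t<\ell(y*t)<\ooh$, then
$\langle y*t,t\rangle\in\Lambda$;
\item[(b)] if $\langle z,e\rangle\in\Lambda$ and
$t\in L\cap(e,\ell(z))$, then $\langle z,t\rangle\in\Lambda$;
\item[(c)] if $\langle z,e\rangle\in\Lambda$, $e<t\in L$ and
$z*t\ne\infty$, then every $\ncal$-step $f<\ell(z)$ from $t$ toward $e$
is in $L$.
\end{enumerate}
Then there is a condition $r$, with $L^r=L$ and $\ncal^r=\ncal$, whose
points are those of $Y$ and a new point $z_e$ of level $e$ for each
$\langle z,e\rangle\in\Lambda$, with the following property. If $\pi$
witnesses $w\le p$ and
\begin{enumerate}
\item[(d)] whenever $\langle z,e\rangle\in\Lambda$, $e<t\in L^p$ and
$\pi(z)\ne\infty$, every $\ncal^p$-step $f<\ell(z)$ from $t$ toward $e$
is in $L$,
\end{enumerate}
then $\pi$, extended by $\pi(z_e)=\pi(z)$, witnesses $r\le p$.
\end{lemma}

\begin{proof}
Write also $z_{\ell(z)}=z$ and $\infty_t=\infty$. For $x=z_e\in Y^r$ and
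$t>e$ let $x\cdot t=(z*t)_t$ if $t\in L$, and $x\cdot t=\infty$
otherwise. This makes sense by (a) and (b), and only
\ref{df:poset}(iii) needs checking. Let $f$ be an $\ncal$-step from
$t\in L$ toward $e$; then $(z*f)*t=z*t$. If $f\in L$, this gives
$(x\cdot f)\cdot t=x\cdot t$. If $f\notin L$, then $x\cdot f=\infty$,
and $z*t=\infty$ too: by (c) if $f<\ell(z)$, and because $z*f=\infty$
if $f>\ell(z)$.

Now let $f$ be an element $t>e$ of $L^p$, or an $\ncal^p$-step from such
a $t$ toward $e$; then $\pi(z*f)=\pi(z)\cdot_p f$. If $f\in L$, this is
\eqref{eq:ext} for $x$. If $f\notin L$, then $x\cdot f=\infty$, and
$\pi(z)\cdot_p f=\infty$ too: by (d) if $f<\ell(z)$, and because
$z*f=\infty$ if $f>\ell(z)$.
\end{proof}

Call a condition $p$ {\em closed} if $L^p$ is $\ncal^p$-closed, and
{\em full} if $y\cdot t\ne\infty$ for all $y\in Y^p$ and $t\in L^p$.

\begin{lemma}\label{lm:dense}
Let $p\in P_\scal$.
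\begin{enumerate}
\item[(a)] Adding finitely many ordinals to $L^p$ gives an extension of
$p$.
\item[(b)] If $L^p\subset N\in\scal$, then adding $N$ to $\ncal^p$ gives
an extension of $p$.
\item[(c)] $p$ has a closed and full extension.
\item[(d)] If $z\in Y^p_+$ and $\sigma<\ell(z)$, then there are a
condition $q\le p$ and a point $y\in Y^q\setm Y^p$ of level $\sigma$
with $y^p=z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \ref{df:poset}(iv), for $t\notin L^p$ both sides of
\ref{df:poset}(iii) are $\infty$.

(b) Every $N$-step toward an element of $N$ is plain.

For (c) and (d) we may assume, by (a) and lemma \ref{lm:closure}, that
$p$ is closed and $\sigma\in L^p$. Add a new point $u_e$ on each level
$e\in L^p$. For $y\in Y^p$ and $t\in L^p$ replace the value
$y\cdot t=\infty$, wherever it occurs, by $u_t$, and put
$u_e\cdot t=u_t$ for $e<t$ in $L^p$. As $L^p$ is closed, the result is a
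full condition, and $u_e\mapsto\infty$ shows that it extends $p$. This
proves (c), and (d) for $z=\infty$. For $z\in Y^p$ apply lemma
\ref{lm:lower} to $w=p$ and $\Lambda=\{z\}\times(L^p\cap\ell(z))$.
\end{proof}

\begin{definition}\label{df:space}
Let $\gcal$ be $P_\scal$-generic and $X=\bigcup\{Y^p:p\in\gcal\}$. For
$y\in X_+$ and $p\in\gcal$ we compute $y^p$ in any $q\in\gcal$ with
$q\le p$ and $y\in Y^q_+$. We give $X_+$ the topology generated by the
sets
$$
U_p(z)=\{y\in X_+:y^p=z\},\qquad p\in\gcal,\ z\in Y^p_+ .
$$
\end{definition}

\begin{theorem}\label{tm:main}
Assume CH, and let $\scal$ be tame and stationary in $[\ooh]^\omega$.
Then $P_\scal$ preserves $\oo$ and satisfies the $\oot$-c.c. In
$V^{P_\scal}$ the space $X_+$ is compact, Hausdorff and
$0$-dimensional, and
\begin{enumerate}
\item[(i)] for each $\sigma<\ooh$ the $\sigma^{\rm th}$
Cantor--Bendixson level of $X$ is the countably infinite set
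$\{y\in X:\ell(y)=\sigma\}$;
\item[(ii)] $X_+$ is countably tight;
\item[(iii)] if $A\subset X$ is countable and $\infty\in\overline A$,
then for some $\delta<\ooh$ all points of level at least $\delta$ belong
to $\overline A$.
\end{enumerate}
Consequently, $X$ is locally compact, normal, countably tight, initially
$\oot$-compact and non-compact.
\end{theorem}

The proof occupies the rest of this section. We first settle compactness
and (i). Then we define twins (definition \ref{df:twin}) and amalgamate
them (lemma \ref{lm:amalg}), which yields both the preservation of
cardinals and (ii). Part (iii) is lemma \ref{lm:tail}.

\begin{lemma}\label{lm:compact}
$X_+$ is compact, Hausdorff and $0$-dimensional, $X$ is not compact, and
\ref{tm:main}{\rm(i)} holds.
\end{lemma}

\begin{proof}
The map $y\mapsto\langle y^p:p\in\gcal\rangle$ embeds $X_+$ into the
inverse limit of the finite discrete spaces $Y^p_+$. It is onto: given a
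thread $\langle z_p:p\in\gcal\rangle$, take $p$ with $\ell(z_p)$ minimal;
then $z_q=z_p$ for all $q\le p$ in $\gcal$. The sets $U_p(z)$ form a
neighbourhood base at $z$, and all points of $U_p(z)\setm\{z\}$ have
level less than $\ell(z)$. By lemma \ref{lm:dense}(d), $U_p(z)$ has
infinitely many points on each level $\sigma<\ell(z)$. So $\infty$ is
not isolated, and (i) follows by induction on $\sigma$.
\end{proof}

Fix a large regular $\theta$. We call $M\prec H(\theta)$ {\em suitable}
if $\str,\scal\in M$ and either $M$ is countable and $M\cap\ooh\in\scal$,
or $|M|=\oo$ and $M^\omega\subset M$. Put $N=M\cap\ooh$. A condition $p$
is {\em prepared} for $M$ if it is closed, $\sup(N\cap b)\in L^p$ for
all $b\in L^p$, and, when $M$ is countable, $N\in\ncal^p$. The first two
demands can always be met by enlarging $L^p$.

Until the end of the proof of lemma \ref{lm:amalg} we fix such $M$, $N$
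and $p$, and write $L=L^p$ and $R=L\cap N$. For $\sigma\in L\setm N$ let
$$
\gamma(\sigma)=\sup(N\cap\sigma),\qquad
\delta(\sigma)=\min((N\cup\{\ooh\})\setm\sigma).
$$
Let $\Gamma$ be the set of the ordinals $\gamma(\sigma)$. Note that
$\Gamma\subset L\setm N$. We call $\gamma\in\Gamma$ {\em inner} if
$\delta(\gamma)\in L$. In that case $\gamma\sqsubseteq\delta(\gamma)$,
because $C_{\delta(\gamma)}\cap N$ is cofinal in $N\cap\delta(\gamma)$.
For $y\in Y^p$ of level $\sigma\notin R$ put
$$
\bar y=\begin{cases}
y\cdot_p\delta(\sigma)&\text{if $\gamma(\sigma)$ is inner,}\\
\infty&\text{otherwise.}
\end{cases}
$$

\begin{lemma}\label{lm:bar}
If $\sigma\in L\setm N$ and $\sigma<t\in R$, then $\gamma(\sigma)$ is
inner, and $y\cdot_p t=\bar y\cdot_p t$ for each $y\in Y^p$ of level
$\sigma$.
\end{lemma}

\begin{proof}
We use induction on $t$. Let $\delta=\delta(\sigma)$ and
$i=\pos_t(\sigma)$. If $i\in N$, then the plain step $e$ from $t$ toward
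$\sigma$ is in $R\cap[\delta,t)$. So $\gamma(\sigma)$ is inner and
$y\cdot t=(y\cdot e)\cdot t=(\bar y\cdot e)\cdot t=\bar y\cdot t$. If
$i\notin N$, then $\delta=c_t(\min(N\setm i))$ by lemma
\ref{lm:basic}(a). For countable $N$ this says that $\delta$ is an
$\ncal^p$-step from $t$ toward $\sigma$. For uncountable $N$ the set
$N\cap\oot$ is an ordinal, so $\min(N\setm i)=\oot$ and $\delta=t$. In
both cases the conclusion follows.
\end{proof}

For $\gamma\in\Gamma$ choose $\alpha_\gamma\in N\cap\gamma$ above all
those of the following finitely many ordinals which exist and are less
than $\gamma$:
\begin{equation}\label{eq:alpha}
\rho,\qquad \sup(K\cap\gamma),\qquad \min((K\cap N)\setm\rho)
\qquad(\rho\in L,\ K\in\ncal^p).
\end{equation}
The intervals $Z_\gamma=(\alpha_\gamma,\gamma)$ will be called
{\em zones}. They are disjoint from each other, from $L$, and from all
the intervals $[\gamma',\delta(\gamma'))$, $\gamma'\in\Gamma$.

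\begin{definition}\label{df:twin}
A closed condition $q\in M$ is a {\em twin} of $p$ if there is an order
isomorphism $\sigma\mapsto\sigma'$ of $L$ onto $L^q$ such that
\begin{enumerate}
\item[(1)] $\sigma'=\sigma$ for $\sigma\in R$, and
$\alpha_{\gamma(\sigma)}<\sigma'<\delta(\sigma)$ for
$\sigma\in L\setm R$;
\item[(2)] with $\langle\sigma,n\rangle'=\langle\sigma',n\rangle$ and
$\infty'=\infty$ we have $Y^q=\{y':y\in Y^p\}$, and
$(y\cdot_p t)'=y'\cdot_q t'$ for $y\in Y^p$ and $t\in L$.
\end{enumerate}
\end{definition}

Requirements (1) and (2) can be expressed with parameters from $M$, and
$p$ itself meets them. So twins exist by elementarity, and any one
property of $p$ and its points with parameters in $M$ can be reflected
to a twin. Since $q\in M$, we have $\sigma'\in Z_{\gamma(\sigma)}\cap N$
for $\sigma\in L\setm R$, and $K\subset N$ for $K\in\ncal^q$.

\begin{lemma}\label{lm:amalg}
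If $q$ is a twin of $p$, then $p$ and $q$ have a common extension
$r\in P_\scal$ in which $(y')^p=\bar y$ for each $y\in Y^p\setm M$.
\end{lemma}

\begin{proof}
Write $L'=L^q$ and $\ncal=\ncal^p\cup\ncal^q$. In this proof ``step''
means ``$\ncal$-step''. Let $J$ be the closure of
$\{\pos_t(\sigma):\sigma\le t,\ \sigma,t\in L'\}$ given by lemma
\ref{lm:closure}(a) for $\ncal$. Let $D$ be the set of those ordinals
$c_s(j)$, with $s\in L'$ and $j\in J\cap o(s)$ a limit, which lie in a
zone and are not in $L'$. The set of levels of $r$ will be
$$
L^*=L\cup L'\cup D.
$$
Call a model $K$ {\em high} if $K\in\ncal^p$ and $N\cap\oo\subset K$.
There are no high models when $M$ is uncountable. We begin with three
claims about steps.

\begin{claim}\label{cl:high}
Let $K\in\ncal^p$.
\begin{enumerate}
\item[(a)] If $K$ meets $Z_\gamma$, then $K$ is cofinal in $\gamma$ and
$K$ is high.
\item[(b)] If $K$ is high and $i\in(N\cap\oot)\setm K$, then
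$K\cap N\cap\oot\subset i$.
\item[(c)] If $s\in K\cap N$ lies in a zone, $\sigma\in(L\cup L')\cap s$
and $\pos_s(\sigma)\in N\setm K$, then $s$ is long and $\sigma$ lies in
the zone of $s$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of claim \ref{cl:high}]
(a) $K$ is cofinal in $\gamma$ by \eqref{eq:alpha}. So $\gamma$ is a
limit point of $N$ of countable cofinality, and $\gamma\notin N$. Hence
$M$ is countable, and $K$ is high by (T1). Part (b) is lemma
\ref{lm:basic}(b).

(c) Let $i=\pos_s(\sigma)$. By (a) and (b), $K\cap N$ misses $[i,\oot)$.
As $o(s)\in K\cap N$, it follows that $s$ is long. It also follows that
$K\cap N$ misses $[\sigma,s)$, since $K\cap N$ is closed under $\pos_s$.
So $s=\min((K\cap N)\setm\rho)$ for every $\rho\in[\sigma,s)$, and
\eqref{eq:alpha} gives $L\cap[\sigma,s)=\emptyset$. Since
$\Gamma\subset L$, the ordinal $\sigma$ is neither in $L$ nor in an
earlier zone.
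\end{proof}

\begin{claim}\label{cl:D}
Let $e<t$ be in $L'\cup D$. Then $\pos_t(e)\in J$, the plain step from
$t$ toward $e$ is in $L'\cup\{e\}$, and every step from $t$ toward $e$
which lies in a zone is in $L'\cup D$.
\end{claim}

\begin{proof}[Proof of claim \ref{cl:D}]
Take $s\in L'$ with $t\sqsubseteq s$. For the first two assertions we
may replace $t$ by $s$, and they are clear if $e\in L'$. So let $e\in D$
and $b=\min(L'\setm e)$. If $u\in L'$ and $C_u$ meets $[e,b)$, then
$b\sqsubseteq u$ because $L'$ is closed. Applying this to some $u\in L'$
with $e\sqsubseteq u$, we get $e\sqsubseteq b$. Hence, if $C_s$ meets
$[e,b)$, then $e\sqsubseteq s$, $\pos_s(e)=o(e)\in J$, and the plain
step is $e$. Otherwise $\pos_s(e)=\pos_s(b)$ and the plain step is in
$L'$. Finally, a step which is not plain is $t$ or has the form $c_s(j)$
with $j\in J\cap o(s)$ a limit.
\end{proof}

\begin{claim}\label{cl:inner}
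Let $\gamma$ be inner and $\delta=\delta(\gamma)$.
\begin{enumerate}
\item[(a)] If $t\in L$ and $C_t$ meets $Z_\gamma$, then
$C_t\cap\gamma=C_\delta\cap\gamma$.
\item[(b)] If $t\in L$, $\sigma\in Z_\gamma\cap N$, and $e<\gamma$ is an
$\ncal^p$-step from $t$ toward $\sigma$, then $e$ is the plain step from
$\delta$ toward $\sigma$.
\item[(c)] Let $e$ be a step from $t\in L'$ toward
$\sigma\in[\gamma,\delta)$, and assume that $e$ is an $\ncal^q$-step or
$t\notin R$. Then $e$ is an $\ncal^q$-step from $t$ toward $\delta$ or
an $\ncal^p$-step from $\delta$ toward $\sigma$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of claim \ref{cl:inner}]
(a) As $L$ is closed and misses $Z_\gamma$, we have
$\gamma\sqsubseteq t$. We also know that $\gamma\sqsubseteq\delta$.

(b) By (a), $i=\pos_t(\sigma)=\pos_\delta(\sigma)\in N$, and it is enough
to show that $e$ is plain. Let $e$ be a $K$-step, $K\in\ncal^p$. Then
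$e\in K\cap Z_\gamma$, so $K$ is high and cofinal in $\gamma$. Applying
$\pos_t$ in $K$ and $\pos_\delta$ in $N$ we see that $o(\gamma)<\oot$ is
a limit point of both $K$ and $N$. By (T2) and claim \ref{cl:high}(b) we
get $i\in K$, as required.

(c) If $t\notin R$ and $t\in K\in\ncal^p$, then claim \ref{cl:high}(c)
gives $\pos_t(\delta)\in K$, because $\delta$ lies in no zone. So if
$e\ge\delta$, then by \eqref{eq:step} it is an $\ncal^q$-step from $t$
toward $\delta$. Let $e<\delta$. Then $C_t$ meets $[\gamma,\delta)$ and
$\sup(C_t\cap\delta)\in N$, so $\delta\sqsubseteq t$. Since $e\notin N$,
either $e$ is plain, or $t\notin R$ and $e$ is a $K$-step with
$K\in\ncal^p$. In the latter case $\delta=c_t(\pos_t(\delta))\in K$. In
both cases $e$ is a step of the same kind from $\delta$.
\end{proof}

The levels in $D$ are needed because a high model may contain an element
of $L'\setm R$, and then it creates steps that $q$ did not take into
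account. We deal with these as follows. Let $t\in D$ and
$i\in N\cap o(t)$. Say that $t$ is {\em $i$-tied to $s$} if $s\in L'$ is
long and lies in the zone of $t$, $c_s(i+\omega)=c_t(i+\omega)$, and
there is an $i$-chain $K_0,\dots,K_k$ of high models with $s\in K_0$ and
$o(t)\in K_k$.

As $i<o(t)<\oot$, two such chains can be joined at their last members.
So by (T3) there is at most one such $s$. By claim \ref{cl:high}(b),
elements of $D\cap N$ are never tied. Moreover
\begin{equation}\label{eq:tied}
\parbox{0.82\textwidth}{if $\sigma\in(L\cup L')\cap t$ and $t$ is
$\pos_t(\sigma)$-tied to $s$, then $\sigma<s$,
$\pos_s(\sigma)=\pos_t(\sigma)$, and $\sigma$ is an element of $L'$ in
the zone of $t$.}
\end{equation}
Indeed, $C_s$ and $C_t$ agree below $c_t(\pos_t(\sigma)+\omega)$, and
claim \ref{cl:high}(c) applies to $K_0$.

Let $Y=Y^p\cup Y^q$. Let $\pi_p:Y_+\to Y^p_+$ and $\pi_q:Y_+\to Y^q_+$
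be the retractions with $\pi_p(y')=\pi_q(y)=\bar y$ for
$y\in Y^p\setm M$. For $y\in Y_+$ put $y*t=y$ if $t\le\ell(y)$, and for
$t>\ell(y)$ let
\begin{equation}\tag{$\bullet$}
y*t=\begin{cases}
\pi_p(y)\cdot_p t&\text{if $t\in L$,}\\
\pi_q(y)\cdot_q t&\text{if $t\in L'$,}\\
(y\cdot_q s)*t&\text{if $t\in D$ is $\pos_t(\ell(y))$-tied to $s$,}\\
\infty&\text{otherwise.}
\end{cases}
\end{equation}
The first two clauses agree on $R$ by lemma \ref{lm:bar}. By
\eqref{eq:tied}, the third clause is a legitimate recursion on
decreasing levels. Note that $\ell(y)<t<\ell(y*t)<\ooh$ can occur in
two ways only. In both, $\ell(y)$ lies in a zone $Z_\gamma$, and
\begin{equation}\label{eq:over}
\parbox{0.82\textwidth}{either $\gamma$ is inner,
$t\in L\cap[\gamma,\delta(\gamma))$ and $\ell(y*t)=\delta(\gamma)$,\\
or $t\in D\cap Z_\gamma$ and $\ell(y*t)\in Z_\gamma$.}
\end{equation}

We show that $w=\langle L^*,Y,*,\ncal\rangle$ is a precondition, and
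that $\pi_p$ and $\pi_q$ witness $w\le p$ and $w\le q$. By $(\bullet)$,
equation \eqref{eq:ext} is trivial for $\pi_p$ if $e\in L$, and for
$\pi_q$ if $e\in L'$. So let $y\in Y$, $\sigma=\ell(y)<e<t\in L^*$, and
let $e$ be a step from $t$ toward $\sigma$. We prove
\begin{equation}\tag{$\dag$}
(y*e)*t=y*t
\end{equation}
by downward induction on $\sigma$, and check the remaining instances of
\eqref{eq:ext} on the way. The following cases are exhaustive, because
all steps from elements of $L\setm R$ are $\ncal^p$-steps.

\case{Case 1.} {\em $t\in L$ and $e$ is an $\ncal^p$-step.}

If $e\in L$, then $(\dag)$ follows from \ref{df:poset}(iii) for $p$,
applied to $\pi_p(y)$. Let $e\notin L$. As $L$ is closed, $\sigma$ lies
in a zone $Z_\gamma$, and by \eqref{eq:step} we have $e<\gamma\le t$. So
$y*e$ is $\infty$ or has its level in $Z_\gamma$. Both $(\dag)$ and
\eqref{eq:ext} now follow from the equation $\pi_p(y*e)=\pi_p(y)$. If
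$\gamma$ is not inner, then its two sides are $\infty$. If $\gamma$ is
inner and $\delta=\delta(\gamma)$, then $e$ is the plain step from
$\delta$ toward $\sigma$ by claim \ref{cl:inner}(b). Hence $e\in L'$ and
$$
\pi_p(y*e)=(y\cdot_q e)\cdot_q\delta=y\cdot_q\delta=\pi_p(y).
$$

\case{Case 2.} {\em $t\in L'$, and $e$ is an $\ncal^q$-step or
$t\notin R$.}

\case{Subcase 2.1.} $\sigma\in L'$.

If $e$ is an $\ncal^q$-step, then $e\in L'$ and $(\dag)$ holds in $q$.
Otherwise $t\notin R$ and $e$ is a $K$-step with $K\in\ncal^p$ and
$i=\pos_t(\sigma)\in N\setm K$. By claim \ref{cl:high}, $K$ is high, $t$
is long, $\sigma$ and $e$ are in the zone of $t$, and $o(e)\notin N$. So
$e\in D$ by claim \ref{cl:D}, and the one-element chain $K$ shows that
$e$ is $i$-tied to $t$. Thus $y*e=y\cdot_q t$, which gives $(\dag)$.

\case{Subcase 2.2.} $\sigma\in L\setm R$.

If $\gamma(\sigma)$ is not inner, then $R\subset\sigma$ by lemma
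\ref{lm:bar}. Now $y*e$ is $\infty$ or a point of $Y^p$ of level $e$, so
$\pi_q(y*e)=\infty=\pi_q(y)$. This gives $(\dag)$ and \eqref{eq:ext}.

Let $\gamma(\sigma)$ be inner and $\delta=\delta(\sigma)$, and apply
claim \ref{cl:inner}(c). If $e$ is an $\ncal^q$-step from $t$ toward
$\delta$, then $e\in L'$ and $(\dag)$ follows from \ref{df:poset}(iii)
for $q$, applied to $\bar y$. If $e$ is an $\ncal^p$-step from $\delta$
toward $\sigma$, then $e\in L$ and
$$
\pi_q(y*e)=(y\cdot_p e)\cdot_p\delta=y\cdot_p\delta=\pi_q(y),
$$
which again gives $(\dag)$ and \eqref{eq:ext}.

\case{Case 3.} {\em $t\in D$, say $t\in Z_\gamma$.}

\case{Subcase 3.1.} $\sigma\notin Z_\gamma$.

Here $\sigma\le\alpha_\gamma$, and $y*t=\infty$ by \eqref{eq:tied}.
Suppose that $x=y*e$ satisfies $x*t\ne\infty$. By \eqref{eq:over},
either $\ell(x)=e$ or $\ell(x)\le\alpha_\gamma$. So $\ell(x)<t$, and $t$
must be $\pos_t(\ell(x))$-tied. By \eqref{eq:tied} it follows that
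$e=\ell(x)\in L'\cap Z_\gamma$, and also that
$\pos_t(\sigma)\ne\pos_t(e)$. Hence $e$ is a $K$-step which is not
plain, and lemma \ref{lm:basic}(a) gives $e=\min(K\setm\sigma)$ and
$e\sqsubseteq t$. In particular $o(e)<\oot$. Being tied, $t$ is not in
$N$, so $K\in\ncal^p$ and $K$ is high. Since $o(e)\in K\cap N\cap\oot$
and $\pos_e(\alpha_\gamma)\in N\cap o(e)$, we get
$\pos_e(\alpha_\gamma)\in K$. But then
$\min(C_e\setm\alpha_\gamma)\in K\cap[\sigma,e)$, a contradiction.

\case{Subcase 3.2.} $\sigma\in Z_\gamma$.

Now $y\in Y^q$. Let $i=\pos_t(\sigma)$. We have $i\in N$ because
$t\sqsubseteq u$ for some $u\in L'$.

Suppose first that $e$ is plain. Then $e\in L'$ and $\pos_t(e)=i$. If
$t$ is not $i$-tied, both sides of $(\dag)$ are $\infty$. If $t$ is
$i$-tied to $s$, then $e$ is also the plain step from $s$ toward
$\sigma$, and so
$$
(y*e)*t=((y\cdot_q e)\cdot_q s)*t=(y\cdot_q s)*t=y*t.
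$$

Suppose now that $e$ is a $K$-step and $i\notin K$. If $K\in\ncal^q$,
then $e,t\in N$, so neither of them is ever tied and both sides of
$(\dag)$ are $\infty$. If $K\in\ncal^p$, then $K$ is high and
$o(e),o(t)\in K\cap(i,\oot)$. Hence $e\notin N$, and $e\in D$ by claim
\ref{cl:D}. As $e\sqsubseteq t$, we have $\pos_e(\sigma)=i$ and
$c_e(i+\omega)=c_t(i+\omega)$. By appending $K$ to a chain we see that
$e$ is $i$-tied to $s$ if and only if $t$ is. If there is no such $s$,
both sides of $(\dag)$ are $\infty$. Otherwise put $z=y\cdot_q s$. Then
$(\dag)$ reads $(z*e)*t=z*t$. This is trivial if $e\le\ell(z)$, and
follows from \eqref{eq:step} and the induction hypothesis if
$e>\ell(z)$.

\medskip
So $w$ is a precondition and $w\le p,q$. It remains to apply lemma
\ref{lm:lower}. Let $\Lambda$ consist of the pairs
$\langle z,e\rangle\in Y^q\times L^*$ with $e<\ell(z)$ such that for
some $\gamma\in\Gamma$ either $e,\ell(z)\in Z_\gamma$, or
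$\gamma\le e<\ell(z)=\delta(\gamma)$. Then \ref{lm:lower}(a) holds by
\eqref{eq:over}, and \ref{lm:lower}(b) is clear. To check
\ref{lm:lower}(c), and \ref{lm:lower}(d) for $p$ and $q$, let
$\langle z,e\rangle\in\Lambda$, $e<t\in L^*$, and let $f<\ell(z)$ be a
step from $t$ toward $e$.

Assume that $e,\ell(z)\in Z_\gamma$. If $t\in L'\cup D$, then $f\in L^*$
by claim \ref{cl:D}. Let $t\in L\setm R$. If $\gamma$ is not inner, then
$\pi_p(z)=z*t=\infty$ and nothing is required. If $\gamma$ is inner and
$\delta=\delta(\gamma)$, then claims \ref{cl:inner}(a) and \ref{cl:D}
show that $f$ is the plain step from $\delta$ toward $e$, or
$f=c_\delta(j)$ for a limit $j\in J$. In both cases $f\in L^*$.

Assume that $\gamma\le e<\ell(z)=\delta(\gamma)$. Then $\gamma$ is inner
and $e\in L$. If $t\in D$, then $t>\ell(z)$ and $z*t=\infty$ by
\eqref{eq:tied}, so nothing is required. If $t\in L\cup L'$, then by
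claim \ref{cl:inner}(c) the ordinal $f$ is an $\ncal^p$-step toward $e$
from an element of $L$. So $f\in L$.

The condition $r$ given by lemma \ref{lm:lower} is as required.
\end{proof}

\begin{corollary}\label{cr:cardinals}
$P_\scal$ preserves $\oo$ and satisfies the $\oot$-c.c.
\end{corollary}

\begin{proof}
Let $M$ be suitable and let $E\in M$ be a maximal antichain. Let $p_0$
be a condition, with $M\cap\ooh\in\ncal^{p_0}$ if $M$ is countable.
Extend $p_0$ to a prepared condition $p$ below an element of $E$. Then
$p$ has a twin which is below an element of $E\cap M$. By lemma
\ref{lm:amalg}, that element is compatible with $p_0$.

By CH, every $E$ belongs to an uncountable suitable $M$, and the above
gives $E\subset M$. So $P_\scal$ has the $\oot$-c.c. As $\scal$ is
stationary, any condition and any name belong to a countable suitable
$M$. By lemma \ref{lm:dense}(b) and the above, the condition has an
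$(M,P_\scal)$-generic extension. So $\oo$ is preserved.
\end{proof}

\begin{lemma}\label{lm:tight}
In $V^{P_\scal}$ the space $X_+$ is countably tight.
\end{lemma}

\begin{proof}
For $x\in X$ let $H(x)=\{y\in X_+:y^p\cdot_p\ell(x)=x\}$, where
$p\in\gcal$ and $x\in Y^p$. This set is clopen, and by
\eqref{eq:pattern} it does not depend on $p$. It contains $x$ and no
other point of level at least $\ell(x)$.

We have to show that a set which contains the closures of its countable
subsets is closed. Suppose that $p_0$ forces that $\dot A$ is such a set
and that $z\in Y^{p_0}_+$ is in its closure but not in $\dot A$. Take a
countable suitable $M$ containing $p_0$ and $\dot A$, and let $p_1$ be
$p_0$ with $N=M\cap\ooh$ added.

Work for a moment in an extension by a generic filter containing $p_1$.
The set $A$ is countably compact and $z\in\overline A$. So there is
$y\in A$ such that
\begin{equation}\label{eq:same}
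y\in H(x)\iff z\in H(x)\qquad\text{for all }x\in X\cap M.
\end{equation}
These sets $H(x)$ separate the points of $X_+\cap M$, and $y\ne z$.
Hence $y\notin M$. Fix $p_2\le p_1$ with $y\in Y^{p_2}$ which forces
$y\in\dot A$ and \eqref{eq:same}.

Let $p\le p_2$ be any condition prepared for $M$. By lemma \ref{lm:bar}
and \eqref{eq:same}, the points $\bar y$ and $z$ of $Y^p_+\cap M$ belong
to the same sets $H(x)$ with $x\in Y^p\cap M$. So $\bar y=z$. Choose a
twin $q$ of $p$ which forces $y'\in\dot A$. The condition $r$ of lemma
\ref{lm:amalg} forces $y'\in\dot A\cap M\cap U_p(z)$. The conditions $p$
are dense below $p_2$, so $p_2$ forces that $z$ is in the closure of the
countable set $\dot A\cap M$. This contradicts $z\notin\dot A$.
\end{proof}

The next lemma is the reason why \eqref{eq:ext} was demanded for steps
and not only for $e=t$.

\begin{lemma}\label{lm:tail}
In $V^{P_\scal}$ statement \ref{tm:main}{\rm(iii)} holds.
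\end{lemma}

\begin{proof}
Let $p_0$ force that $\dot A=\{\dot a_n:n<\omega\}\subset X$ has
$\infty$ in its closure. For each $n$ take a maximal antichain $E_n$
below $p_0$ consisting of conditions $v$ which decide $\dot a_n$ to be a
point of $Y^v$. By the $\oot$-c.c.\ there is $\delta<\ooh$ such that
$L^v\cup\bigcup\ncal^v\subset\delta$ for all $v\in\bigcup_n E_n$.

Let $p\le p_0$, $z\in Y^p$ and $\ell(z)\ge\delta$. It is enough to find
$r\le p$ forcing $\dot A\cap U_p(z)\ne\emptyset$. We may assume that $p$
is closed and full and $\delta\in L^p$. Since $p$ forces that $\dot A$
meets $U_p(\infty)$, there are $n$, $v\in E_n$, $x\in Y^v$ and a closed
and full $s\le p,v$ such that $v\Vdash\dot a_n=x$ and $x^p=\infty$ in
$s$. In the rest of the proof $y^p$ and $y^v$ are computed in $s$. Put
$$
L=L^p\cup(L^s\cap\delta),\quad
Y=Y^p\cup\{y\in Y^s:\ell(y)<\delta\},\quad
\ncal=\ncal^p\cup\ncal^v .
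$$
Define $\pi:Y_+\to Y^p_+$ by $\pi(y)=z$ if $y\in Y$ and $y^p=\infty$,
and $\pi(y)=y^p$ otherwise. Put $y*t=y$ for $t\le\ell(y)$, and for
$t>\ell(y)$ let
$$
y*t=\begin{cases}
y\cdot_s t&\text{if $t<\delta$,}\\
\pi(y)\cdot_p t&\text{if $t\in L^p\setm\delta$,}\\
\infty&\text{otherwise.}
\end{cases}
$$

Let $\ell(y)<e\le t\in L^p$, where $e$ is $t$ or an $\ncal^p$-step from
$t$ toward $\ell(y)$. We claim that
\begin{equation}\label{eq:graft}
\pi(y*e)=\pi(y)\cdot_p e .
\end{equation}
If $e\ge\delta$, then $e\in L^p$ by \eqref{eq:step} and the closedness
of $p$, so \eqref{eq:graft} holds by definition. Let $e<\delta$. As $s$
is closed and full, $y*e=y\cdot_s e$ is a point of $Y$, and
$(y*e)^p=y^p\cdot_p e$. If $y^p=\infty$, then both sides of
\eqref{eq:graft} are $z$. If $y^p\ne\infty$, then
$y^p\cdot_p e\ne\infty$ because $p$ is closed and full, and both sides
are $y^p\cdot_p e$.

Now $w=\langle L,Y,*,\ncal\rangle$ is a precondition. Indeed, for
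$t<\delta$ requirement \ref{df:poset}(iii) is inherited from $s$. If
$t\in L^p\setm\delta$, then every $\ncal$-step $e$ from $t$ toward
$\ell(y)$ is an $\ncal^p$-step, and \eqref{eq:graft} gives
$$
(y*e)*t=\pi(y*e)\cdot_p t=(\pi(y)\cdot_p e)\cdot_p t=y*t .
$$
By \eqref{eq:graft}, $\pi$ witnesses $w\le p$. Since $s\le v$ and
$L^v\subset\delta$, the map $y\mapsto y^v$ witnesses $w\le v$.

Apply lemma \ref{lm:lower} with
$\Lambda=\{\langle u,e\rangle\in Y^p\times L^p:\delta\le e<\ell(u)\}$.
Assumptions (a) and (b) are clear, (c) and (d) hold for $p$ because $p$
is closed, and (d) is vacuous for $v$. We get a condition $r\le p,v$. As
$\pi(x)=z$, it forces $\dot a_n=x\in U_p(z)$.
\end{proof}

\begin{corollary}\label{cr:closed}
If $F\subset X$ is closed in $X$, then either $F$ is compact and
$|F|\le\oot$, or $F$ contains all points of $X$ above some level and
$|X\setm F|\le\oot$.
\end{corollary}

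\begin{proof}
A compact $F$ is covered by finitely many sets $U_p(z)$ with $z\in X$,
so the levels of its points are bounded. If $F$ is not compact, then
$\infty$ is in its closure in $X_+$, and we can apply lemmas
\ref{lm:tight} and \ref{lm:tail}.
\end{proof}

\begin{corollary}\label{cr:initial}
$X$ is normal and initially $\oot$-compact.
\end{corollary}

\begin{proof}
By corollary \ref{cr:closed}, one of any two disjoint closed sets is
compact. As $X$ is regular, it is normal.

Let $\mathcal U$ be an open cover of $X$ with $|\mathcal U|\le\oot$. As
$|X|=\ooh$, some $U\in\mathcal U$ has size $\ooh$. By corollary
\ref{cr:closed} the set $X\setm U$ is compact, so $\mathcal U$ has a
finite subcover.
\end{proof}

This completes the proof of theorem \ref{tm:main}.

\section{Making a tame family stationary}\label{sc:tame}

We still have to provide the family $\scal$. Like the $\Delta$-function
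in \cite{BS}, it is added by countable approximations. Let $Q$ be the
set of all countable tame families, ordered by reverse inclusion.

\begin{theorem}\label{tm:tame}
Assume CH. Then $Q$ is $\sigma$-closed and satisfies the $\oot$-c.c.,
and the union $\scal$ of a $Q$-generic filter is tame and stationary in
$[\ooh]^\omega$.
\end{theorem}

\begin{proof}
A family is tame as soon as its finite subfamilies are. So $Q$ is
$\sigma$-closed and $\scal$ is tame.

To see that $\scal$ is stationary, let $\acal\in Q$ and let $\dot F$ be
a name for a function from $[\ooh]^{<\omega}$ to $\ooh$. Take a
countable $M\prec H(\theta)$ containing $\str$, $\acal$ and $\dot F$,
and let $N=M\cap\ooh$. Let $\bcal$ be the union of a decreasing sequence
of conditions from $M$ which starts with $\acal$ and meets every dense
set in $M$. Each $K\in\bcal$ is an element of $M$. So $\hgt K<\hgt N$,
and $N$ contains $K$ together with its limit points. Hence
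$\bcal\cup\{N\}$ satisfies (T1) and (T2). There is no new instance of
(T3): $N$ contains every relevant $i$, so it cannot occur in an
$i$-chain, and no other member has height at least $\hgt N$. Thus
$\bcal\cup\{N\}$ is a condition, and it forces that $N\in\scal$ is
closed under $\dot F$.

Now let $\acal_\xi\in Q$ for $\xi<\oot$. Choose models $W_\xi$ which
contain all elements and all limit points of the members of $\acal_\xi$.
By CH, the $\Delta$-system lemma and a count of isomorphism types, there
are $\xi\ne\eta$ and an order isomorphism $h:W_\xi\to W_\eta$ with the
following properties: $h$ is the identity on $W=W_\xi\cap W_\eta$,
$\acal_\eta=\{h[K]:K\in\acal_\xi\}$, and $h$ maps the limit points of
each $K\in\acal_\xi$ onto those of $h[K]$. Since $\oo\in W$, the models
$W_\xi$ and $W_\eta$ have the same height, and $h$ preserves heights. By
lemma \ref{lm:basic}(b), $W\cap\oot$ is an initial segment of both
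$W_\xi\cap\oot$ and $W_\eta\cap\oot$.

We show that $\acal_\xi\cup\acal_\eta$ is tame. By symmetry we may
assume that the model $N$ in definition \ref{df:tame} belongs to
$\acal_\eta$. Write $\tilde K=h[K]$ for $K\in\acal_\xi$ and $\tilde K=K$
for $K\in\acal_\eta$. Then $K\cap N\subset\tilde K$.

Let $\gamma$ be a common limit point of $N$ and $K\in\acal_\xi$. Then
$\gamma\in W$, so $\gamma$ is a limit point of $\tilde K$. If
$\gamma<\oot$, then also $K\cap\gamma=\tilde K\cap\gamma$. So (T1) and
(T2) for $K$ and $N$ follow from the same statements for $\tilde K$ and
$N$.

Finally, let $i$, $K_0,\dots,K_k$, $s$ and $s'$ be as in (T3). If
$i\in W$, then $h$ fixes $i$, $\oot$, and every point shared by a member
of $\acal_\xi$ and a member of $\acal_\eta$. So
$\tilde K_0,\dots,\tilde K_k$ is an $i$-chain in $\acal_\eta$, and
therefore $s=s'$.

If $i\notin W$, then $W\cap\oot\subset i$. So the chain lies entirely in
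$\acal_\eta$ or entirely in $\acal_\xi$, and only the second case needs
attention. In that case $s,s'\in W$. Suppose that $s\ne s'$. As both are
long, neither is a limit point of the ladder of the other. So there is a
largest $\tau$ with $\tau\sqsubseteq s$ and $\tau\sqsubseteq s'$, and
$c_s(i+\omega)\le\tau<s$. By elementarity $o(\tau)\in W$. But
$i<o(\tau)<\oot$, a contradiction.
\end{proof}

\begin{proof}[Proof of theorem \ref{tm:intro}]
Force with $Q$. By theorem \ref{tm:tame} this preserves cardinals and
CH, so $\langle C_t:t<\ooh\rangle$ remains a $\square_\oot$-sequence,
and it adds a stationary tame family $\scal$. Now force with $P_\scal$
and apply theorem \ref{tm:main} and corollary \ref{cr:closed}.
\end{proof}

By Stone duality, the final model also contains a superatomic Boolean
algebra of width $\omega$ and height $\ooh$. Furthermore, $X_+$ is a
countably tight compact space in which no sequence from $X$ of length
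$\omega$, $\oo$ or $\oot$ converges to the non-isolated point $\infty$.

For initial $\oo$-compactness the example of \cite{JS} was improved to a
first countable one in \cite{JKS}. We have not obtained the
corresponding improvement here.

\begin{problem}
Can there be a first countable, initially $\oot$-compact $T_3$ space
which is not compact?
\end{problem}

The result one would really like is theorem \ref{tm:intro} with an
arbitrary cardinal in place of $\oot$. Our proof stops at $\oot$ because
lemma \ref{lm:bar} and claim \ref{cl:high} need ladders of order type at
most $\oot$. On longer ladders the positions common to two countable
models need not form an initial segment of either of them, and the
amalgamation breaks down.

\begin{problem}
Given a cardinal $\kappa\ge\ooh$, is it consistent that there is a
countably tight, initially $\kappa$-compact $T_3$ space which is not
compact? Can there be a locally compact scattered space of width
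$\omega$ and height $\omega_4$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{Ba} J. Bagaria, {\em Thin-tall spaces and cardinal sequences},
in: Open Problems in Topology II, Elsevier, 2007, 115--124.

\bibitem{BS} J. E. Baumgartner and S. Shelah, {\em Remarks on
superatomic Boolean algebras}, Ann. Pure Appl. Logic 33 (1987),
109--129.

\bibitem{BK} C. Brech and P. Koszmider, {\em Thin-very tall compact
scattered spaces which are hereditarily separable}, Trans. Amer. Math.
Soc. 363 (2011), 501--519.

\bibitem{Dow} A. Dow, {\em Generalized side-conditions and
Moore--Mr\'owka}, Topology Appl. 197 (2016), 75--101.

\bibitem{JK} H. Jakob and J. Krueger, {\em A side condition principle
with applications}, arXiv:2611.04362.

\bibitem{JKS} I. Juh\'asz, P. Koszmider and L. Soukup, {\em A first
countable, initially $\omega_1$-compact but non-compact space}, Topology
Appl. 156 (2009), 1863--1879.

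\bibitem{JS} I. Juh\'asz and L. Soukup, {\em How to force a countably
tight, initially $\omega_1$-compact and non-compact space?}, Topology
Appl. 69 (1996), 227--250; arXiv:math/9505203.

\bibitem{Ma} J. C. Mart\'{\i}nez, {\em A consistency result on thin-very
tall Boolean algebras}, Israel J. Math. 123 (2001), 273--284.

\bibitem{MW} M. A. Mota and W. Weiss, {\em Generalized symmetric systems
and thin-very tall compact scattered spaces}, arXiv:1507.04026.

\bibitem{Ra} M. Rabus, {\em An $\omega_2$-minimal Boolean algebra},
Trans. Amer. Math. Soc. 348 (1996), 3235--3244.

\bibitem{To1} S. Todor\v cevi\'c, {\em A note on the proper forcing
axiom}, in: Axiomatic Set Theory, Contemp. Math. 31, Amer. Math. Soc.,
1984, 209--218.

\bibitem{To2} S. Todor\v cevi\'c, {\em Walks on Ordinals and Their
Characteristics}, Progress in Mathematics 263, Birkh\"auser, 2007.

\bibitem{VV} B. Veli\v ckovi\'c and G. Venturi, {\em Proper forcing
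remastered}, arXiv:1110.0610.

\end{thebibliography}

\end{document}
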